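\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[sc]{mathpazo}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\B}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\W}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Var}{Var}

\title{Gaussian Perturbations and a Deterministic $(1+\eps)^r$-Approximation\\ for Counting Bases of Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $\eps>0$, we approximate the number of bases of any matroid of rank $r$ within a factor of $(1+\eps)^r$, and its logarithm within a factor of $1+\eps$, in deterministic polynomial time with an independence oracle. The previous guarantees, due to Anari, Oveis Gharan, and Vinzant, were $e^r$ and $2$. We also approximate the number of common bases of two matroids on $n$ elements within a factor of $(1+\eps)^n$. By a lower bound of Azar, Broder, and Frieze, none of these results can hold with running time polynomial in $1/\eps$.

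The proof has two main ingredients. The first is a concavity theorem for the maximum weight of a basis under independent random weights. It leads to a randomized estimator that makes only a constant number of projections onto the base polytope. The second is that every estimator of this form is fooled by Gaussians of logarithmic dimension.
\end{abstract}

\section{Introduction}

In oracle models, randomness is provably needed for accurate counting. The volume of a convex body is the standard example \cite{BF87}, and the bases of a matroid are its discrete counterpart. We study how well one can count bases without randomness.

Let $M$ be a matroid of rank $r$ on $[n]$, given by an oracle that tests independence. We write $\B_M$ for its set of bases, $\cP_M$ for the convex hull of their indicator vectors, and
\[ g_M(\lambda)=\sum_{B\in\B_M}\lambda^B,\qquad \lambda^B=\prod_{i\in B}\lambda_i, \]
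for its basis generating polynomial. The number $|\B_M|$ can be approximated deterministically within $c^r$ for some constant $c$. Our main question is how small $c$ can be. We ask the same about the common bases of two matroids.

\subsection{Previous Work}

Anari, Oveis Gharan, and Vinzant \cite{AOV18} proved that $g_M$ is log-concave. They deduced that an entropy maximization program yields a number $\beta$ with
\[ \max\{e^{-r}\beta,\sqrt\beta\}\le|\B_M|\le\beta, \]
and they obtained a factor of $e^{3r}$ for common bases. To our knowledge these have remained the best deterministic guarantees for general matroids. With randomness there is now an FPRAS for one matroid \cite{ALOV19} and for two \cite{OAI26,CL26}.

Azar, Broder, and Frieze \cite{ABF94} showed that a deterministic algorithm making $k=2^{o(n)}$ queries must lose a factor of $2^{\Omega(n/\log^2k)}$.

For the permanent of a nonnegative $r\times r$ matrix, Dong and Jain \cite{DJ26} recently obtained a deterministic factor of $(1+\eps)^r$, and Kudria, Luo, and Majid \cite{KLM26} obtained $e^{o(r)}$. These algorithms use the zeros of the matching polynomial and correlation decay for matchings, which are not available for general matroids.

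\subsection{Our Results}

Our main result brings both guarantees of \cite{AOV18} arbitrarily close to one.

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$ there is a deterministic polynomial time algorithm that, given an independence oracle for a matroid $M$ of rank $r$, outputs $\beta$ with
\[ \max\{(1+\eps)^{-r}\beta,\ \beta^{1-\eps}\}\le|\B_M|\le\beta. \]
\end{theorem}

By truncation, the same holds for independent sets of size $k$, with $k$ in place of $r$. The first guarantee also extends to weighted counts.

\begin{theorem}\label{thm:weighted}
For every fixed $\eps>0$, given $M$ and $\lambda\in\mathbb Q_{>0}^n$, one can compute in deterministic polynomial time a number $\beta$ with $(1+\eps)^{-r}\beta\le g_M(\lambda)\le\beta$.
\end{theorem}

For two matroids our error is measured by the size of the ground set.

\begin{theorem}\label{thm:two}
For every fixed $\eps>0$, given independence oracles for matroids $M,N$ on $[n]$ and $\lambda\in\mathbb Q_{>0}^n$, one can compute in deterministic polynomial time a number $\beta$ with
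\[ (1+\eps)^{-n}\beta\le\sum_{B\in\B_M\cap\B_N}\lambda^B\le\beta. \]
\end{theorem}

For this problem we also remove a logarithm from the lower bound of \cite{ABF94}.

\begin{proposition}\label{prop:lower}
A deterministic algorithm making at most $k$ queries cannot approximate the number of common bases of two matroids of rank $r$ on $2r$ elements within a factor smaller than $(4/3)^{\lfloor r/(\lceil\log_2k\rceil+2)\rfloor}$.
\end{proposition}

The exponents in our running times grow very quickly as $\eps\to0$. Two questions remain open: whether a factor of $2^{o(r)}$ is possible in polynomial time, and whether $n$ can be replaced by $r$ in Theorem~\ref{thm:two} when $n/r$ is unbounded.

\subsection{Techniques}

Let $h(y)$ be the maximum weight of a basis under weights $y$, and let $\xi$ be a standard Gaussian vector. We study
\[ V_t(y)=\log\E\, e^{h(y+\sqrt t\xi)}. \]
At $t=0$ this is computed by the greedy algorithm. For a large constant $t$ it is within $\eps n$ of $\log g_M(e^y)+tr/2$. Using log-concave polynomials we prove that $\nabla^2V_t\preceq(1+2/\sqrt t)I$. This bound is integrable and independent of the dimension, so we can follow $V_t$ in a constant number of steps. The steps discretize the control representation of Bou\'e and Dupuis \cite{BD98}, which is closely related to stochastic localization \cite{Eld13}.

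We then remove the randomness. A function whose Hessian has bounded absolute row sums is fooled by Gaussians of dimension $O(\log n)$. Gaussian comparison was combined with dimension reduction by Meka \cite{Mek15}, and was recently applied to submodular functions in \cite{AUV26}. Our estimator composes gradients adaptively, so its Hessian has no such bound. We show that it is uniformly close to a function that does, using an idea from equilibrium propagation \cite{SB17}.

This gives an error of $\eps n$ in the logarithm. To reach $\eps r$, we build weighted ground sets of size $O(r)$ greedily, in a constant number of batches. For two matroids, we continue the Gaussian flow with noise shared between them. This produces a soft intersection of the kind introduced by Chen and Liu \cite{CL26}.

\subsection{Algorithmic Framework}\label{sec:framework}

A \emph{model} is a matroid of rank at most $m$ with $m$ \emph{active} elements and any number of \emph{passive} elements, which carry fixed weights $w$. Let $h(y)$ be the maximum weight of a basis when the active elements have weights $y\in\R^m$. For $0<\kappa\le1$ put
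\begin{equation}\label{eq:f}
f(y)=\max\Big\{\langle q,(y,w)\rangle-\frac\kappa2\|q\|^2\ :\ q\text{ in the base polytope}\Big\}.
\end{equation}
Then $f$ is convex, $h-\kappa m\le f\le h$, and $\nabla f(y)\in[0,1]^m$ is the active part of the maximizer. Throughout, $U$ is either the identity or, when the active elements come in pairs, the projection that averages the two entries of each pair.

A \emph{program} consists of a rational $\kappa$ and a finite list of instructions, neither depending on the model. Starting from an input $y\in\R^m$, each instruction creates a vector in $\R^m$. It may draw a fresh standard Gaussian, form a rational linear combination of earlier vectors, or apply $U$ or $\nabla f$ to an earlier vector. The program outputs one of its vectors, $z$, and a \emph{cost} $c$. The cost is a fixed rational combination of terms $\|u\|^2$, where each $u$ is a vector of the program that always lies in $[0,1]^m$.

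A program is a \emph{$\delta$-policy} for $V:\R^m\to\R$ if on every input $y$
\begin{align}
\E[f(y'+z)-c]&\le V(y')\quad\text{for all }y'\in\R^m,\tag{P1}\\
\E[f(y+z)-c]&\ge V(y)-\delta m.\tag{P2}
\end{align}
All our algorithms construct a policy and then evaluate these expectations deterministically.

\subsection{Organization}

Section~\ref{sec:prelim} collects background. Section~\ref{sec:concave} proves the concavity theorem, Section~\ref{sec:policies} constructs policies, and Section~\ref{sec:derand} derandomizes them. Theorems~\ref{thm:main} and~\ref{thm:weighted} are proved in Section~\ref{sec:one}. Theorem~\ref{thm:two} and Proposition~\ref{prop:lower} are proved in Section~\ref{sec:two}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are natural, $\|\cdot\|$ is the Euclidean norm, $y(S)=\sum_{i\in S}y_i$, and $\Phi$ is the standard normal distribution function. A \emph{constant} may depend on accuracy parameters but not on the input. Since $\eps$ is arbitrary, it suffices to prove two-sided estimates with $O(\eps)$ in place of $\eps$.

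\subsection{Log-Concave Polynomials}

\begin{theorem}[\cite{AOV18}]\label{thm:aov}
For every matroid $M$, the function $\log g_M$ is concave on $\R_{\ge0}^n$.
\end{theorem}

\begin{theorem}[\cite{ALOV18,BH20}]\label{thm:criterion}
Consider a homogeneous polynomial of degree $d\ge2$ in which every monomial of degree $d$ has a positive coefficient. If the Hessian of each partial derivative of order $d-2$ has exactly one positive eigenvalue, then the polynomial is log-concave on the nonnegative orthant.
\end{theorem}

\subsection{Matroids}

We use the following standard facts; see \cite{Fuj05}. As a function of all the weights, $h$ is convex, nondecreasing, and $1$-Lipschitz in each coordinate. It satisfies $h(y+a\one)=h(y)+ar$ and $h(y\vee y')+h(y\wedge y')\le h(y)+h(y')$.

The \emph{threshold} $\tau_i$ of an element $i$ is the largest $t$ such that the elements of weight at least $t$ span $i$. Adding a parallel copy of $i$ with weight $w$ increases $h$ by $(w-\tau_i)_+$. Thresholds can only increase when weights are raised or copies are added. If $B_0$ is a maximum weight basis, then every element is spanned by the elements of $B_0$ that are at least as heavy.

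A separable strictly convex rational quadratic can be minimized exactly over $\cP_M$ in polynomial time. In particular, this computes $f$ and $\nabla f$.

\subsection{Gaussian Integrals}

\begin{lemma}\label{lem:step}
Let $V:\R^m\to\R$ be Lipschitz, let $u$ lie in the range of $U$, and put $y^-=y+\eta u+\sqrt\eta\,U\xi$. Then
\[ D:=\log\E\, e^{V(y+\sqrt\eta U\xi)}-\E V(y^-)+\frac\eta2\|u\|^2\ge0. \]
If $\nabla^2V\preceq I/(2\eta)$, then $D\le\eta\,\E\|u-U\nabla V(y^-)\|^2$. If $u=0$, $\eta\le1$, and $V$ is convex and $1$-Lipschitz in each coordinate, then $D\le2\sqrt\eta\,m$.
\end{lemma}

\begin{proof}
The quantity $D$ is the relative entropy of the law of $y^--y$ with respect to the density proportional to $\exp(V(y+z)-\|z\|^2/2\eta)$ on the range of $U$. Under the Hessian bound this density is $1/(2\eta)$-strongly log-concave. The second claim is then its logarithmic Sobolev inequality \cite{BE85}, since the logarithm of the ratio of the two densities has gradient $u-U\nabla V$. For the last claim, $\E V(y^-)\ge V(y)$ and $\log\E e^{\sqrt\eta\|\xi\|_1}\le2\sqrt\eta\,m$.
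\end{proof}

\section{Concavity for Random Maximum Weight Bases}\label{sec:concave}

We show that $\log\E e^{h(Y)}$ is concave in the logarithms of the distribution functions of independent weights. The polynomial in the proof is an instance of the construction of Lorentzian polynomials from M-convex functions \cite{BH20}. We verify what we need directly.

\begin{theorem}\label{thm:concave}
Let $Y,Y',Y''$ be random weight vectors for a matroid, each with independent coordinates and with $\E e^{\|\cdot\|_1}$ finite. If their distribution functions satisfy $F_i=\sqrt{F_i'F_i''}$ for all $i$, then
\[ \log\E e^{h(Y)}\ge\tfrac12\log\E e^{h(Y')}+\tfrac12\log\E e^{h(Y'')}. \]
\end{theorem}

\begin{proof}
By truncating, rounding, translating, and taking limits, we may assume that the weights lie in a finite set $0=s_0<\dots<s_k$ and equal $0$ with positive probability. For each \emph{type} $x=(i,j)$ with $1\le j\le k$, let $\alpha_x$ be an independent Poisson variable with mean
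\[ \Lambda_x=\log F_i(s_j)-\log F_i(s_{j-1}). \]
The largest $s_j$ with $\alpha_{(i,j)}>0$, or $0$ if there is none, has the law of $Y_i$. Let $R_j$ be the set of $i$ with $\alpha_{(i,j')}>0$ for some $j'\ge j$, and put $G(\alpha)=\sum_j(s_j-s_{j-1})\rank(R_j)$. Then
\[ \E e^{h(Y)}=e^{-\sum_x\Lambda_x}\sum_\alpha e^{G(\alpha)}\frac{\Lambda^\alpha}{\alpha!}. \]
As $\Lambda$ is linear in $\log F$, it suffices to show that the last sum is log-concave in $\Lambda$. It is the limit of $d!\,d^{-d}Q_d(d,\Lambda)$, where
\[ Q_d(w,\Lambda)=\sum_{|\alpha|\le d}e^{G(\alpha)}\frac{\Lambda^\alpha}{\alpha!}\frac{w^{d-|\alpha|}}{(d-|\alpha|)!}. \]
Apply Theorem~\ref{thm:criterion} to $Q_d$, and in each Hessian take the Schur complement of the $(w,w)$ entry. It remains to prove, for every $\alpha$, that the matrix $(1-e^{-S_{xx'}})_{x,x'}$ is positive semidefinite, where
\[ S_{xx'}=G(\alpha+\one_x)+G(\alpha+\one_{x'})-G(\alpha)-G(\alpha+\one_x+\one_{x'})=\sum_j(s_j-s_{j-1})P^j_{xx'}. \]
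Here $P^j_{xx'}=1$ if both types have level at least $j$ and their elements are equal or parallel non-loops of $M/R_j$. Otherwise $P^j_{xx'}=0$. Each $P^j$ consists of disjoint all-ones blocks, so it is positive semidefinite.

Let $t(x)$ be the largest $j$ such that $R_j$ spans the element of $x$, or $0$ if there is none. The sets $R_j$ grow as $j$ decreases, and parallel elements stay parallel under contraction until both become loops. So $P^j_{xx'}=1$ implies that $t(x)=t(x')<j$ and that $P^{j'}_{xx'}=1$ for all $t(x)<j'\le j$. Telescoping gives
\[ 1-e^{-S_{xx'}}=\sum_j(e^{-s_{j-1}}-e^{-s_j})\,e^{s_{t(x)}/2}P^j_{xx'}e^{s_{t(x')}/2}, \]
which is a sum of positive semidefinite matrices.
\end{proof}

We apply this to a model whose passive weights are perturbed at a rate $s\ge0$. Replace each passive weight $w_i$ by $\max\{w_i,Z_i\}$, where the $Z_i\in[-\infty,\infty)$ are independent, have distribution functions $G_i^s$ for fixed $G_i>0$, and satisfy $\E e^{Z_i}<\infty$. Define
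\begin{equation}\label{eq:V}
V_t(y,s)=\log\E\exp h(y+\sqrt t\xi,\ w\vee Z).
\end{equation}
At $s=0$ the passive weights are unchanged. The function $V_t$ is convex in $y$ and $1$-Lipschitz in each $y_i$.

\begin{corollary}\label{cor:semi}
For $t>0$, the function $V_t(y,s)-\frac12(1+2/\sqrt t)\|y\|^2$ is jointly concave in $(y,s)$.
\end{corollary}

\begin{proof}
Let $Y_i=y_i+\sqrt t\xi_i$. By Theorem~\ref{thm:concave}, the average of $V_t(y+v,s+\sigma)$ and $V_t(y-v,s-\sigma)$ is at most the value of \eqref{eq:V} when each $Y_i$ is replaced by $\tilde Y_i$, where
\[ \Pr[\tilde Y_i\le y_i+\sqrt t\,u]=\sqrt{\Phi(u-a)\Phi(u+a)},\qquad a=v_i/\sqrt t. \]
Since $\Phi$ is log-concave, $\tilde Y_i$ stochastically dominates $Y_i$. As a function of one weight $x$, $e^h$ has the form $\max\{b,b'e^x\}$ with $b,b'\ge0$. So each replacement multiplies $\E e^h$ by at most $\E e^{\tilde Y_i}/\E e^{Y_i}$.

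The Mills ratio bound gives $-\Phi\cdot(\log\Phi)''=\Phi'\cdot(u+\Phi'/\Phi)\le(1+u_+)\Phi'$. Integrating by parts and expanding in $a$,
\begin{align*}
\frac{\E e^{\tilde Y_i}}{\E e^{Y_i}}-1&=\sqrt t\int e^{\sqrt tu-t/2}\Big(\Phi(u)-\sqrt{\Phi(u-a)\Phi(u+a)}\Big)du\\
&\le\frac{a^2\sqrt t}2\int e^{\sqrt tu-t/2}(1+u_+)\Phi'(u)\,du+o(a^2)\le\frac{v_i^2}2\Big(1+\frac2{\sqrt t}\Big)+o(v_i^2).
\end{align*}
Thus the function in the statement has nonpositive upper symmetric second derivative along every line. Being continuous, it is concave.
\end{proof}

\section{Policies Along a Gaussian Flow}\label{sec:policies}

\begin{theorem}\label{thm:flow}
Let $V_0:\R^m\to\R$ be convex and $1$-Lipschitz in each coordinate, and put $V_t(y)=\log\E e^{V_0(y+\sqrt tU\xi)}$. Let $T$ be a perfect square, and suppose that $\nabla^2V_t\preceq(C/\sqrt t)I$ for $0<t\le T$. Then every $\delta$-policy for $V_0$ can be turned into a $K\delta$-policy for $V_T$, where $K=2e^{8C\sqrt T}$. The new program depends only on the old one and on $C,T,\delta$.
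\end{theorem}

\begin{proof}
Let $J$ be a large perfect square and $k$ a large integer. Put $\eta=T/J$ and $C_j=C/\sqrt{j\eta}$. We may assume that $\eta\le1$ and $\eta C_j\le1/16$ for $j\ge1$. Starting with the given policy $\Pi_0$, we construct $\delta_j$-policies $\Pi_j$ for $V_{j\eta}$.

On input $y$, the program $\Pi_{j+1}$ first chooses a drift $u$. If $j=0$, then $u=0$. Otherwise it runs $\Pi_j$ on $y$ independently $k$ times, with outputs $z_1,\dots,z_k$, and sets
\[ u=\frac1k\sum_{l=1}^kU\nabla f(y+z_l). \]
It then moves to $y^-=y+\eta u+\sqrt\eta\,U\xi$, pays $\frac\eta2\|u\|^2$, and runs $\Pi_j$ from $y^-$. It outputs the total displacement and total cost of this move and this last run.

Property (P1) follows by induction from the inequality $D\ge0$ in Lemma~\ref{lem:step}, applied at $y'$. For (P2), that lemma allows $\delta_1=\delta+2\sqrt\eta$.

Now let $j\ge1$, $V=V_{j\eta}$, and $\bar u=\E\nabla f(y+z_1)$. Convexity of $f$, with (P1) and (P2), gives
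\[ V(y')\ge V(y)-\delta_jm+\langle\bar u,y'-y\rangle\quad\text{for all }y'. \]
Since $\nabla^2V\preceq C_jI$, this forces $\|\bar u-\nabla V(y)\|^2\le2C_j\delta_jm$. Hence $\E\|u-U\nabla V(y)\|^2\le(2C_j\delta_j+1/k)m$. Also $\E\|y^--y\|^2\le2\eta m$, and $\nabla V$ is $C_j$-Lipschitz. Therefore
\begin{equation}\label{eq:nu}
\eta\,\E\|u-U\nabla V(y^-)\|^2\le\nu_jm,\qquad\nu_j=4\eta C_j\delta_j+\frac{2\eta}k+4\eta^2C_j^2.
\end{equation}
By Lemma~\ref{lem:step} we can take $\delta_{j+1}=\delta_j+\nu_j$. Finally, $\sum_j\eta C_j\le2C\sqrt T$ and $\sum_j\eta^2C_j^2\le C^2\eta(1+\log J)$. So $\delta_J\le K\delta$ once $J$ and $k$ are large enough.
\end{proof}

The program with $z=0$, $c=0$, and $\kappa=\delta$ is a $\delta$-policy for $h$. By Corollary~\ref{cor:semi}, we can apply Theorem~\ref{thm:flow} to it with $U=I$ and $C=2+\sqrt T$. We call the result the \emph{standard policy}. It is a $K\delta$-policy for $V_T(\cdot,0)$, and $K$ depends only on $T$. We next show that it remains nearly optimal at rate $s$ if $V_T(y,\cdot)$ is nearly linear on $[0,s]$.

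\begin{lemma}\label{lem:transfer}
Let $(z,c)$ be the output of the standard policy on $y$. For every Lipschitz $G$,
\begin{equation}\label{eq:valid}
\E[G(y+z)-c]\le\log\E e^{G(y+\sqrt T\xi)}.
\end{equation}
Fix $s>0$ and put $\Delta_t(y)=V_t(y,s/2)-\frac12V_t(y,0)-\frac12V_t(y,s)$. For some $K'\ge K$ depending only on $T$,
\begin{equation}\label{eq:transfer}
V_T(y,s)\le\E[V_0(y+z,s)-c]+K'\big(\Delta_T(y)+\delta m\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $y=y_J,y_{J-1},\dots,y_0=y+z$ be the successive positions of the policy, and let $u_j$ be the drift used from $y_{j+1}$ to $y_j$. Applying $D\ge0$ at each step gives \eqref{eq:valid}.

Fix $t=j\eta>0$ and a point $x$. Corollary~\ref{cor:semi} gives
\[ V_t(x,s/2)\ge\tfrac12V_t(x+v,0)+\tfrac12V_t(x-v,s)-\tfrac{C_j}2\|v\|^2. \]
Bound the first two terms on the right by their tangents at $x$ and optimize over $v$. This yields
\begin{equation}\label{eq:graddiff}
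\|\nabla V_t(x,0)-\nabla V_t(x,s)\|^2\le8C_j\Delta_t(x).
\end{equation}
Put $a_j=\E\Delta_{j\eta}(y_j)$ and
\[ D_j(\sigma)=\E\big[V_{(j+1)\eta}(y_{j+1},\sigma)-V_{j\eta}(y_j,\sigma)+\tfrac\eta2\|u_j\|^2\big]\ge0. \]
For $j\ge1$, Lemma~\ref{lem:step} with \eqref{eq:nu} and \eqref{eq:graddiff} gives $D_j(0)\le\nu_jm$ and $D_j(s)\le2\nu_jm+16\eta C_ja_j$. Consequently
\[ a_{j+1}=a_j+D_j(s/2)-\tfrac12D_j(0)-\tfrac12D_j(s)\ge(1-8\eta C_j)a_j-2\nu_jm. \]
We have $\sum_j\eta C_j\le2C\sqrt T$ and $2\sqrt\eta+\sum_j\nu_j\le K\delta$. It follows that $a_j\le e^{32C\sqrt T}(\Delta_T(y)+2K\delta m)$ for all $j\ge1$. Also $D_0(s)\le2\sqrt\eta\,m$. Summing the bounds on $D_j(s)$ proves \eqref{eq:transfer}, because $\sum_jD_j(s)=V_T(y,s)-\E[V_0(y+z,s)-c]$.
\end{proof}

\section{Derandomization}\label{sec:derand}

Call a differentiable function $G$ \emph{$L$-smooth} if
\[ \|\nabla G(x)\|_\infty\le L\quad\text{and}\quad\|\nabla G(x)-\nabla G(x')\|_\infty\le L\|x-x'\|_\infty\qquad\text{for all }x,x'. \]
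The main result of this section is the following.

\begin{theorem}\label{thm:derand}
Fix a program and constants $L,\delta>0$. In time polynomial in $m$ one can list a multiset of rational values for its Gaussian draws with the following property. If $\tE$ denotes the average over this multiset, then for every model with $m$ active elements, every input, and every $L$-smooth $G$,
\[ |\E G(z)-\tE G(z)|\le\delta m\quad\text{and}\quad|\E c-\tE c|\le\delta m. \]
\end{theorem}

We need three lemmas.

\begin{lemma}\label{lem:smooth}
The function $f$ in \eqref{eq:f} is $(2/\kappa)$-smooth.
\end{lemma}

\begin{proof}
We may treat all elements as active. By duality, $f(y)=\min_x\{h(x)+\|y-x\|^2/2\kappa\}$ and $\nabla f(y)=(y-x(y))/\kappa$, where $x(y)$ is the unique minimizer. Suppose $y\le y'$. Replacing $x(y)$ and $x(y')$ by their coordinatewise minimum and maximum does not increase the sum of the two objectives, so $x(y)\le x(y')$. Also $x(y+a\one)=x(y)+a\one$. These two properties make $x(\cdot)$ $1$-Lipschitz in $\ell_\infty$.
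\end{proof}

\begin{lemma}\label{lem:compose}
Let $L\ge1$, and let $f(v)$ and $\Psi(x,v)$ be $L$-smooth, where $v\in\R^m$. Let $a(x)=Ax+b$, where the absolute row and column sums of $A$ are at most $L$. For $0<\rho\le1/(4L)$, the function $x\mapsto\Psi(x,\nabla f(a(x)))$ is uniformly within $3L^3\rho m$ of an $L'$-smooth function, where $L'$ depends only on $L$ and $\rho$.
\end{lemma}

\begin{proof}
For $\sigma\in\{0,\rho\}$ define
\[ Q_\sigma(x)=\max_v\Big\{\frac1\rho f(a(x)+\rho v)-\frac12\|v\|^2+\sigma\Psi(x,v)\Big\}. \]
A maximizer exists and satisfies $v=\nabla f(a(x)+\rho v)+\sigma\nabla_v\Psi(x,v)$. The right side is a $\frac12$-contraction of $v$ in $\ell_\infty$. So the maximizer $v_\sigma(x)$ is unique and $4L^2$-Lipschitz in $\ell_\infty$. It satisfies $\|v_\sigma\|_\infty\le2L$, and hence $\|v_\sigma-\nabla f(a(x))\|_\infty\le3L^2\rho$.

By the envelope theorem, $\nabla Q_\sigma=\rho^{-1}A^\intercal\nabla f(a(x)+\rho v_\sigma)+\sigma\nabla_x\Psi(x,v_\sigma)$. Thus $(Q_\rho-Q_0)/\rho$ is $L'$-smooth. Evaluating each objective at the maximizer of the other gives
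\[ \Psi(x,v_0)\le\frac{Q_\rho(x)-Q_0(x)}\rho\le\Psi(x,v_\rho). \]
Both ends are within $3L^3\rho m$ of $\Psi(x,\nabla f(a(x)))$.
\end{proof}

\begin{lemma}\label{lem:prg}
For fixed $\rho>0$, one can list in time polynomial in $\ell$ a multiset of rational points in $\R^\ell$ over which the average of every $L$-smooth $G$ is within $2\rho L\ell$ of $\E G(\xi)$.
\end{lemma}

\begin{proof}
Let $d$ be the least perfect square above $2\log(2\ell)/\rho^2$. By Hoeffding's inequality, a greedy search finds $v_1,\dots,v_\ell\in\{\pm d^{-1/2}\}^d$ with $|\langle v_i,v_j\rangle|\le\rho$ for $i\ne j$. Put $X_i=\langle v_i,\xi'\rangle$, where $\xi'$ is a standard Gaussian in $\R^d$ independent of $\xi$.

By mollifying, we may assume that $G$ is twice continuously differentiable. Its Hessian has absolute row sums at most $L$. Gaussian integration by parts gives
\[ |\E G(X)-\E G(\xi)|=\Big|\frac12\int_0^1\sum_{i\ne j}\langle v_i,v_j\rangle\,\E\,\partial_i\partial_jG(\sqrt tX+\sqrt{1-t}\,\xi)\,dt\Big|\le\rho L\ell. \]
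Now round each coordinate of $\xi'$ symmetrically to one of a constant number of equally likely rational values, with mean square error at most $\rho^2$. The errors are independent and centered, so each $X_i$ moves by at most $\rho$ in expectation. This changes $\E G(X)$ by at most $\rho L\ell$. The number of outcomes is $2^{O(d)}$, which is polynomial in $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:derand}]
Let $\xi\in\R^{O(m)}$ collect the Gaussian draws, and let $x_1,\dots,x_k$ be the results of the gradient instructions. Then $x_j=\nabla f(a_j(\xi,x_1,\dots,x_{j-1}))$, where $a_j$ is affine and its linear part has absolute row and column sums bounded by a constant. Likewise, $G(z)$ is an $O(1)$-smooth function of $(\xi,x_1,\dots,x_k)$. So is $c$, once we extend $u\mapsto u^2$ linearly outside $[0,1]$.

Use Lemmas~\ref{lem:smooth} and~\ref{lem:compose} to eliminate $x_k,\dots,x_1$ in turn, each with uniform error $\delta m/(4k)$. The result is an $L''$-smooth function of $\xi$ alone, where $L''$ depends only on the program, $L$, and $\delta$. Apply Lemma~\ref{lem:prg} with a small enough constant $\rho$.
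\end{proof}

\begin{corollary}\label{cor:oracle}
Fix a $\delta$-policy for $V$. Given rational weights and a rational $y$, one can compute in deterministic polynomial time $v\in\R$ and $u\in\R^m$ such that
\[ v\ge V(y)-3\delta m\quad\text{and}\quad v+\langle u,y'-y\rangle\le V(y')+2\delta m\quad\text{for all }y'. \]
\end{corollary}

\begin{proof}
Take $v=\tE[f(y+z)-c]$ and $u=\tE\nabla f(y+z)$. By convexity, $v+\langle u,y'-y\rangle\le\tE[f(y'+z)-c]$. Theorem~\ref{thm:derand} applies to all the functions $f(y'+\cdot)$ at once. Now use (P1) and (P2).
\end{proof}

\section{Counting Bases of a Matroid}\label{sec:one}

In this section we prove Theorems~\ref{thm:weighted} and~\ref{thm:main}. We delete loops and write $\phi=\log g_M$. We may assume that $r$ exceeds any given constant, since otherwise we can enumerate the bases.

Let $p$ minimize $\sum_iq_i^2/\lambda_i$ over $q\in\cP_M$. By first-order optimality, $p=\E\one_{B_0}$ for a random basis $B_0$ that always has minimum weight under $(p_i/\lambda_i)_i$. In particular $p>0$, since otherwise every such basis would contain an element with $p_i=0$. Put $\alpha_i=\log(\lambda_i/p_i)$. Optimal bases depend only on the order of the weights, so every $B_0$ has maximum $\alpha$-weight. We may assume that $\alpha$ is rational: round it monotonically and redefine $\lambda_i=p_ie^{\alpha_i}$, changing $\phi(\lambda)$ by at most $\eps r$.

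Let $\zeta>0$ be a small constant. A \emph{mark} is a Gaussian $\omega$ with mean $T^{3/4}-T$ and variance $T$, where $T$ is a large fourth power. Tilting its law by $e^\omega$ moves the mean to $T^{3/4}$. So for large $T$,
\begin{equation}\label{eq:marks}
\gamma:=\E e^\omega\le\zeta,\qquad\E[e^\omega;\omega>0]\ge(1-\zeta)\gamma,\qquad\Pr[\omega>0]\le\frac\gamma{\sqrt{2\pi T}}\le\zeta\gamma.
\end{equation}

Make each element $i$ passive, with weight $\alpha_i$. A \emph{slot} on $i$ is a parallel copy of $i$ with weight $\alpha_i+\omega$, where $\omega$ is an independent mark. For a multiset $X$ of slots put
\[ \W(X)=\log\E e^h,\qquad x_X=\gamma\sum_{i\in X}e^{\alpha_i}\one_i. \]
Define $\W(X,s)$ in the same way, after adding an independent Poisson number of slots, with mean $sp_i/\gamma$, on each $i$. The expectation inside the logarithm also covers these numbers.

We regard the slots of $X$ as active, padding with loops as needed. Then $\W(X,s)=V_T(y,s)$ in the notation of \eqref{eq:V}, where $y$ lists the mean weights of these slots and $Z_i$ is the weight of the heaviest Poisson slot on $i$. In particular, $\W(X,s)$ is concave in $s$.

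\begin{lemma}\label{lem:sandwich}
If $|X|\le tr/\gamma$, then
\[ \phi(\lambda)-r\le\W(X)\le\phi(x_X+\lambda)\quad\text{and}\quad\W(X,s)\ge\phi(x_X+s\lambda)-\zeta(4+2t+s)r. \]
\end{lemma}

\begin{proof}
First, $g_M(\lambda)\le e^{\alpha(B_0)}\prod_i(1+p_i)\le e^{\W(X)+r}$.

Next, deleting the passive elements outside $B_0$ does not change $h$. Bounding the maximum over bases by the sum gives $\W(X)\le\phi(x_X+e^\alpha\one_{B_0})$. Average over $B_0$ and apply Theorem~\ref{thm:aov}.

Finally, for each basis $B$ made of slots, consider the event that exactly the slots of $B$ have positive marks. These events are disjoint, so \eqref{eq:marks} gives
\[ e^{\W(X)}\ge(1-\zeta)^r(1-\zeta\gamma)^{|X|}g_M(x_X). \]
Apply this with the Poisson slots included. Since $g_M$ is multiaffine, averaging over their numbers turns the right side into
\[ (1-\zeta)^r(1-\zeta\gamma)^{|X|}e^{-\zeta sr}g_M\big(x_X+(1-\zeta\gamma)s\lambda\big). \]
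The claim follows by homogeneity.
\end{proof}

The next lemma says that an explicit batch of slots can increase $\W$ at nearly the rate of Poisson slots. We use it first and prove it afterwards.

\begin{lemma}\label{lem:batch}
Fix $\zeta$ and $t_*\ge1$. There is an integer $b$ with $\Omega(r)\le b\le r$ for which the following holds. Given $X$ with $|X|\le t_*r/\gamma$, one can compute in deterministic polynomial time a distribution on at most $n+1$ multisets $X'$ of size $b$, with mean multiplicities $bp/r$, such that
\[ \E\W(X+X')-\W(X)\ge\frac{\gamma b}r\big(\W(X,1)-\W(X)-12\zeta r\big). \]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Assume $\eps\le1/5$. Put $\tau=1/\eps$ and $t_*=\exp(\eps^{-3})$, and take $\zeta\le\eps/(20t_*^2)$. Start with $X_0=\emptyset$ and obtain a random $X_{j+1}$ by applying Lemma~\ref{lem:batch} to each value of $X_j$. Put $t_j=1+j\gamma b/r$ and continue while $t_j\le t_*$. There are a constant number of rounds, so all these distributions have polynomial support.

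We have $\E x_{X_j}+\lambda=t_j\lambda$. By Lemma~\ref{lem:sandwich} and concavity of $\phi$,
\[ d_j:=\phi(\lambda)+r\log t_j-\E\W(X_j)\in[0,\ r+r\log t_j]. \]
Each $X_j$ has $O(r)$ slots, so Corollary~\ref{cor:oracle} and the standard policy compute $\W(X_j)$ within $\eps r$. We can therefore estimate
\[ \max_j\big(\E\W(X_j)-r\log t_j\big)=\phi(\lambda)-\min_jd_j. \]
It remains to show that some $d_j$ is at most $8\eps r$.

Suppose not. Let $t=t_j\ge\eps^{-2}$ and $x=x_{X_j}+\lambda$. Concavity and homogeneity give
\[ \phi(x+\tau\lambda)\ge r\log\Big(1+\frac\tau t\Big)+\frac t{t+\tau}\phi(x)+\frac\tau{t+\tau}\phi(t\lambda). \]
Since $\phi(x)\ge\W(X_j)$, we get $\E[\phi(x+\tau\lambda)-\W(X_j)]\ge\frac\tau{t+\tau}(r+d_j)$. By concavity in $s$ and Lemma~\ref{lem:sandwich},
\[ \E[\W(X_j,1)-\W(X_j)]\ge\frac{\E[\W(X_j,\tau+1)-\W(X_j)]}{\tau+1}\ge\frac{(1+8\eps)r}{(1+\eps)^2t}-8\zeta t_*r. \]
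The first term on the right is at least $(1+4\eps)r/t$. So Lemma~\ref{lem:batch} increases $\E\W$ by at least $(1+\eps)r(t_{j+1}-t_j)/t_j$. Hence $d_{j+1}\le d_j-\eps r\log(t_{j+1}/t_j)$. Summing from the first $t_j\ge\eps^{-2}$ to the last $t_j\le t_*$ makes $d_j$ negative, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:batch}]
For $w\ge0$ put $\psi(w)=\log\E e^{(\omega-w)_+}$. This function is smooth and convex, it decreases to $0$, and $\psi\le e^\psi-1\le\gamma$. Thus
\[ \psi(w)=\int_0^\infty(v-w)_+\psi''(v)\,dv,\qquad\int_0^\infty\psi''(v)\,dv\le1. \]
Choose an integer $H\ge1$ with $\int_H^\infty v\psi''(v)\,dv\le\zeta\gamma$. With $K'$ from Lemma~\ref{lem:transfer}, set
\[ J=\lceil K'/\zeta\rceil,\qquad b'=\lfloor\zeta2^{-J}r/H\rfloor,\qquad b=\lfloor\zeta b'\rfloor,\qquad m=\lceil t_*r/\gamma\rceil. \]
Choose a constant $\delta$ with $K'\delta m\le\zeta\gamma b$.

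Given weights $Y$ on the slots of $X$, let $h_v(Y,X')$ be the maximum basis weight after adding the slots $X'$, all with mark $v$. Define
\[ R(Y,X')=\int_0^H\big(h_v(Y,X')-h(Y)\big)\psi''(v)\,dv. \]
This is monotone and submodular in $X'$. Its increments are at most $\psi(0)\le\gamma$, because the threshold of $i$ is always at least $\alpha_i$.

\emph{Step 1: $R$ is a lower bound on the gain.} We claim that, averaging over the marks of $X'$ only,
\begin{equation}\label{eq:gain}
\log\E e^h\ge h(Y)+R(Y,X').
\end{equation}
Raise the common mark $v$ from $0$ to $\infty$, breaking ties in a fixed order. The order within $X'$ does not change, so a slot of $X'$ that enters the greedy basis never leaves it. Let $w_1\le w_2\le\cdots$ be the entry times, ignoring slots that never enter. Then $h_v(Y,X')-h(Y)=\sum_k(v-w_k)_+$, so $R(Y,X')\le\sum_k\psi(w_k)$.

Now insert these slots in the same order, with arbitrary marks $\omega_k$. For $v$ just above $w_k$, the first $k$ slots lie in an optimal basis. That basis stays optimal if the first $k-1$ marks are raised. Lowering these marks or deleting later slots can only lower thresholds. So the $k$-th insertion gains at least $(\omega_k-w_k)_+$. Independence of the marks gives \eqref{eq:gain}.

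\emph{Step 2: a random element increases $R$.} Fix $Y$ and $X'$. Let $\alpha_i+\sigma_i$ be the threshold of $i$ when $X'$ is present with mark $H$. Adding $X'$ in this way gains at most $H|X'|$. After that, each Poisson slot on $i$ gains at most $(\omega-\sigma_i)_+$. Therefore
\begin{equation}\label{eq:poisson}
V_0(Y,s)-h(Y)\le H|X'|+\frac s\gamma\sum_ip_i\big(e^{\psi(\sigma_i)}-1\big).
\end{equation}
On the other hand,
\[ R(Y,X'+i)-R(Y,X')\ge\int_0^H(v-\sigma_i)_+\psi''(v)\,dv\ge e^{\psi(\sigma_i)}-1-2\zeta\gamma. \]
Let $X''$ consist of $b'$ independent samples from $p/r$. Adding them one at a time gives, for $s\ge2^{-J}$,
\begin{equation}\label{eq:random}
\frac1{b'}\E_{X''}R(Y,X'')\ge\frac\gamma{sr}\big(V_0(Y,s)-h(Y)\big)-3\zeta\gamma.
\end{equation}

\emph{Step 3: choosing a scale.} The slope $a(s)=(\W(X,s)-\W(X))/s$ is nonnegative and nonincreasing. By \eqref{eq:poisson} with $X'=\emptyset$, it is at most $r$. So some $s\in\{1,\frac12,\dots,2^{1-J}\}$ has $a(s/2)-a(s)\le r/J$. For this $s$, which is needed only in the analysis, $\Delta_T(y)\le sr/J$.

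From now on let $Y=y+z$ be produced by the standard policy. Subtracting \eqref{eq:valid} with $G=h$ from \eqref{eq:transfer} gives $\E[V_0(Y,s)-h(Y)]\ge s(a(1)-2\zeta r)$. By \eqref{eq:random},
\[ \frac1{b'}\E R(Y,X'')\ge\frac\gamma r\big(a(1)-5\zeta r\big). \]

\emph{Step 4: choosing the batch.} By Lemma~\ref{lem:smooth}, for every $\kappa$ each function $h_v(\cdot,X')$ is within $\kappa m$ of a $(2/\kappa)$-smooth function. So Theorem~\ref{thm:derand} gives one explicit average $\tilde R(X')=\tE R(Y,X')$ that is within $\zeta\gamma b$ of $\E R(Y,X')$ for all $X'$. The function $\tilde R$ is monotone and submodular. If $|X'|\le b$ and $i$ is sampled from $p/r$, then
\[ \E_i[\tilde R(X'+i)-\tilde R(X')]\ge\frac{\E\tilde R(X'')-\gamma b}{b'}\ge\frac\gamma r\big(a(1)-7\zeta r\big). \]

Starting from the empty multiset, add such an element $b$ times. After each addition, reduce the support of the distribution as in \cite{BF18}. Namely, take a basic optimal solution of the linear program that maximizes the expectation of $\tilde R$ over distributions on the current support with the same mean multiplicities. It is supported on at most $n+1$ multisets. Numerical integration evaluates $\tilde R$ within $\zeta\gamma$ in polynomial time, which loses at most $2\zeta\gamma$ per step. The final distribution satisfies $\E\tilde R(X')\ge\frac{\gamma b}r(a(1)-9\zeta r)$.

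Finally, apply \eqref{eq:valid} with $G$ equal to the left side of \eqref{eq:gain}. With (P2), this gives
\[ \W(X+X')\ge\E[h(Y)-c]+\E R(Y,X')\ge\W(X)+\tilde R(X')-2\zeta\gamma b \]
for each $X'$. Averaging over $X'$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Lambda=\log|\B_M|$. It suffices to estimate $\Lambda$ within $2\eps\Lambda$, since we can then output the smaller of the resulting upper bound and that of Theorem~\ref{thm:weighted}. Take $p$ as above for $\lambda=\one$, with $\alpha_i=\log(1/p_i)$ unrounded. Compute a decomposition $p=\E\one_{B_0}$ with at most $n+1$ bases \cite{GLS88}. By concavity,
\[ \sum_ip_i\log\frac1{p_i}=\E\phi(\one_{B_0}/p)\le\Lambda. \]
So $S=\{i:p_i<e^{-1/\eps}\}$ has $p(S)\le\eps\Lambda$. Let $\lambda'$ equal $1$ outside $S$ and $\one_{B_0}/p$ on $S$. Then $\E\lambda'=\one$, so $\E\phi(\lambda')\le\Lambda$.

Conversely, fix $I\subseteq[n]\setminus S$, and let $J$ range over the subsets of $S$ that complete $I$ to a basis. If there are any, their number is
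\[ \sum_Jp^Je^{\alpha(J)}\le e^{p(S)}\max_Je^{\alpha(J)}. \]
Every element of $S$ is spanned by elements of $B_0\cap S$ that are at least as heavy, so the maximum is attained inside $B_0$. Summing over $I$ gives $\phi(\lambda')\ge\Lambda-p(S)\ge(1-\eps)\Lambda$.

Let $M'$ be the restriction of $M$ to the support of $\lambda'$. The expected rank of its dual is
\[ \sum_{i\notin S}(1-p_i)\le e^{1/\eps}\sum_ip_i\log\frac1{p_i}\le e^{1/\eps}\Lambda. \]
We have $g_{M'}(\lambda')=g_{M'^*}(1/\lambda')\prod_i\lambda_i'$, with the product over the support. Applying Theorem~\ref{thm:weighted} to each dual, with accuracy $\eps e^{-1/\eps}$, estimates $\E\phi(\lambda')$ within $\eps\Lambda$.
\end{proof}

\section{Counting Common Bases of Two Matroids}\label{sec:two}

Let $Z$ be the sum in Theorem~\ref{thm:two}. Matroid intersection decides whether $Z=0$, so assume that $Z>0$ and that both matroids have rank $r$. For $0<\theta\le1$ define the soft intersection
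\[ A_\theta(y,y')=\log\sum_{B\in\B_M,\ B'\in\B_N}e^{y(B)+y'(B')}\theta^{|B\setminus B'|}. \]

\begin{lemma}\label{lem:soft}
We have $\nabla^2A_\theta\preceq I/\theta$. Moreover, $F(a)=A_\theta(\log\lambda+a,-a)$ satisfies
\[ \log Z\le\inf_{a\in\R^n}F(a)\le\log Z+n\sqrt{2\theta}. \]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Use the model $M\oplus N$ with all $m=2n$ elements active. We have
\[ A_1+Tr+m\log\Phi(\sqrt T/2)\le V_T\le A_1+Tr. \]
The upper bound replaces the maximum over bases by the sum. For the lower bound, sum over bases the contribution of the event that $\xi_i>\sqrt T/2$ exactly on that basis. So, for any $\delta>0$, a standard policy with large $T$ and small enough error is a $\delta$-policy for $A_1+Tr$.

Let $U$ average the two copies of each element. Since $\|U(\one_B,\one_{B'})\|^2=2r-|B\setminus B'|$,
\[ \log\E e^{A_1(\,\cdot\,+\sqrt tU\xi)}=tr+A_{\exp(-t/2)}. \]
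Choose a perfect square $T'$ such that $\theta=e^{-T'/2}$ has $\sqrt{2\theta}\le\eps$. By Lemma~\ref{lem:soft}, Theorem~\ref{thm:flow} applies up to time $T'$ with $C=\sqrt{T'}/\theta$. Its constant $K$ depends only on $\eps$, so we may choose $\delta\le\eps/K$, and then $T$. Round $\log\lambda$ to within $\eps$. For any rational $a$, Corollary~\ref{cor:oracle} now gives $v$ and $u$ with
\[ v\ge F(a)-O(\eps n),\qquad v+\langle u,a'-a\rangle\le F(a')+O(\eps n)\quad\text{for all }a'. \]

We next bound a near-minimizer of $F$. Write $e^{F(a)}=\sum_\chi c_\chi e^{\langle a,\chi\rangle}$, with $\chi\in\{0,\pm1\}^n$ and $c_\chi>0$. For some $R$ polynomial in the input size, $e^{F(0)-R}\le\eps Z$, and $F(a)\le F(0)$ implies $\langle a,\chi\rangle\le R$ for all $\chi$. For such $a$, the system
\[ \langle a',\chi\rangle\le\max\{\langle a,\chi\rangle,-R\}\quad\text{for all }\chi \]
is feasible. By Cramer's rule it has a solution with $\|a'\|_\infty\le n!\,R$, and every solution has $F(a')\le F(a)+\eps$. So some $a^*$ with $\|a^*\|_\infty\le n!\,R$ has $F(a^*)\le\inf F+2\eps$.

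Run the central-cut ellipsoid method \cite{GLS88}, at each center $a$ keeping the side $\langle u,a'-a\rangle\le0$. After polynomially many steps, either $u=0$ or some $a'$ with $\|a'-a^*\|_\infty\le\eps$ has been cut off. At that step $v\le\inf F+O(\eps n)$. At every step $v\ge\inf F-O(\eps n)$. By Lemma~\ref{lem:soft}, the smallest $v$ is within $O(\eps n)$ of $\log Z$.
\end{proof}

It remains to prove Lemma~\ref{lem:soft}. We use a version for bases of the Poincar\'e inequality of Chen and Liu \cite{CL26}, and prove it by their Bochner-type method. Encode $(B,B')$ as the basis $S=B\sqcup([n]\setminus B')$ of $M\oplus N^*$. Write $i^*$ for the other copy of an element $i$. Then $B\setminus B'$ corresponds to the pairs $\{i,i^*\}\subseteq S$.

\begin{lemma}\label{lem:poincare}
Let $\mu$ be a distribution on the bases of $M\oplus N^*$ with $\mu(S)\propto e^{y(S)}$. Let $\theta_i=\theta_{i^*}\in(0,1]$, let $\vartheta(S)$ be the product of $\theta_i$ over the pairs contained in $S$, and let $\pi\propto\mu\vartheta$. Then for every vector $v$,
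\[ \Var_\pi v(S)\le\E_\pi\sum_{i\in S}v_i^2/\theta_i. \]
\end{lemma}

\begin{proof}
For $i\in S$ put $b_i=1/\theta_i$ if $i^*\in S$, and $b_i=1$ otherwise. Let $D_iu(S)$ be $u(S)$ minus the $\mu$-average of $u$ over the bases containing $S-i$. Put $\cL u=\sum_{i\in S}b_iD_iu$. Since $\vartheta(S)b_i=\vartheta(S-i)$, grouping terms by $S-i$ shows that
\[ \E_\pi[u'\cL u]=\E_\pi\sum_{i\in S}b_i\,D_iu\,D_iu'. \]
So $\cL$ is self-adjoint and positive semidefinite. By basis exchange, its kernel consists of the constants. For $u(S)=v(S)$, bounding each conditional variance by a second moment gives $\E_\pi[u\cL u]\le\E_\pi\sum_{i\in S}b_iv_i^2$. It therefore suffices to prove $\E_\pi(\cL u)^2\ge\E_\pi[u\cL u]$ for all $u$, since then every nonzero eigenvalue is at least $1$.

For distinct $i,j\in S$ put $b_{ij}=\vartheta(S-i-j)/\vartheta(S)$. This equals $b_ib_j$, unless $j=i^*$, when it equals $b_i$. Hence
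\begin{align*}
(\cL u)^2&=\sum_ib_i(D_iu)^2+\sum_{\{i,i^*\}\subseteq S}(b_i^2-b_i)(D_iu+D_{i^*}u)^2+\sum_{i\ne j}b_{ij}\,D_iu\,D_ju.
\end{align*}
The middle sum is nonnegative. Group the expectation of the last sum by $S-i-j$. In each group, $(i,j)$ is an ordered basis of a rank two contraction, distributed according to $\mu$. Center $u$ in this group and put $\bar u(i)=\E[u\mid i]$. The group contributes a positive multiple of
\[ \E\big[(u-\bar u(i))(u-\bar u(j))\big]=\E\big(u-\bar u(i)-\bar u(j)\big)^2-\E[\bar u(i)\bar u(j)]. \]
The matrix of the law of $(i,j)$ is a positive semidefinite rank one matrix minus its blocks on parallel classes, so it has one positive eigenvalue. Its quadratic form is positive on constants, and $\bar u$ is orthogonal to constants in this form. Thus $\E[\bar u(i)\bar u(j)]\le0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:soft}]
The Hessian of $A_\theta$ is the covariance matrix of $(\one_B,\one_{B'})$, so its bound follows from Lemma~\ref{lem:poincare}. The terms with $B=B'$ give $F\ge\log Z$.

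For the upper bound we use a capacity induction in the style of Gurvits \cite{Gur06}. Let $Z_k(a)$ be the part of $e^{F(a)}$ coming from pairs that agree on $[k]$. It does not depend on $a_1,\dots,a_k$, and $Z_n=Z$. With $x=e^{a_k}$,
\[ Z_{k-1}=Z_-/x+Z_k+\theta Z_+x \]
for some $Z_\pm\ge0$ independent of $x$.

Apply Lemma~\ref{lem:poincare} with $\theta_k=1$ and $\theta_i=\theta$ for $i>k$. For $i<k$ take $\theta_i=\rho^2$ and $e^{a_i}=1/\rho$, and let $\rho\to0$, which forces agreement at $i$. The variable $X=|S\cap\{k,k^*\}|$ then takes the values $0,1,2$ with weights $Z_-,Z_kx,Z_+x^2$, and $\Var X\le\E X$. If $Z_->0$, letting $x\to0$ in $\E[X(X-1)]\le(\E X)^2$ gives $2Z_-Z_+\le Z_k^2$. This is trivial if $Z_-=0$. Therefore
\[ \inf_{a_k}Z_{k-1}=Z_k+2\sqrt{\theta Z_-Z_+}\le(1+\sqrt{2\theta})Z_k. \]
Taking the infima over $a_1,\dots,a_n$ in turn proves the lemma.
\end{proof}

We end with the lower bound, an adversary argument in the spirit of \cite{ABF94}.

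\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $N$ be the partition matroid whose bases are the transversals of $r$ disjoint pairs. Group the pairs into blocks of $s=\lceil\log_2k\rceil+2$ pairs, with at most one smaller block left over. Let $M$ be the direct sum of the uniform matroids of half rank on the blocks. There are $2^r$ common bases.

Run the algorithm on $(M,N)$. In each full block, identify the transversals with $\{0,1\}^s$. Declare dependent those of even parity that are not the intersection of a query with the block. There are at least $2^{s-1}-k\ge2^s/4$ of them. Any two have symmetric difference at least $4$, so the block remains a sparse paving matroid. No answer to a query changes, while the number of common bases drops by a factor of at least $(4/3)^{\lfloor r/s\rfloor}$.
\end{proof}

\end{document}
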